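# Euler hydrodynamics of attractive particle systems in every dimension, without explicit invariant measures

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Euler hydrodynamic limit for nondegenerate, bounded, finite-range, attractive conservative particle systems on $\mathbb Z^d$, $d\ge2$, with no assumption on their invariant measures. For homogeneous or periodic rates, the limit holds almost surely for every measurable initial profile. This covers asymmetric $K$-exclusion and general misanthrope processes. In an arbitrary ergodic environment, we prove the quenched almost sure limit from local equilibrium, and we reduce product initial data to the case of constant profiles. The main obstacle is that some densities may carry no ergodic equilibrium. We overcome it with an entropy inequality for copies of the system whose noise is resampled beyond a moving hyperplane.

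## 1. Introduction and results

### 1.1 Previous work

Under Euler scaling, an attractive conservative particle system should follow the entropy solution of a scalar conservation law. Two kinds of result are known.

* **Any dimension, product invariant measures.** Rezakhanlou [10] proved the limit when there is a product invariant measure at every density. Benjamini, Ferrari and Landim [5] treated the disordered zero-range process, which still has product invariant measures.
* **Dimension one, unknown invariant measures.** Seppäläinen [12] and Rezakhanlou [11] treated nearest-neighbour $K$-exclusion. Bahadoran, Guiol, Ravishankar and Saada treated general attractive systems [1, 2] and then ergodic environments [3]; see the survey [4]. These proofs rest on height functions or on Glimm's scheme, and are one-dimensional.

To my knowledge, no result of the second kind was available for $d\ge2$, even for $K$-exclusion without disorder.

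It is not known whether every density carries a spatially ergodic equilibrium. This is stated as an open problem in [1, §2.3]. At a missing density the system would split into large domains of other densities. In dimension one their arrangement is irrelevant. In higher dimensions it can change the macroscopic evolution (Remark 1). We show that, without disorder, such domains cannot arrange themselves in a way that affects the limit.

### 1.2 The model

Fix $d\ge2$ and $K\ge1$. Configurations are elements of $\{0,\dots,K\}^{\mathbb Z^d}$, and $\tau_x$ denotes translation.

Let $\Lambda\ni0$ be a finite subset of $\mathbb Z^d$. Let $\mathcal T$ be a finite set of maps from $\{0,\dots,K\}^\Lambda$ to itself, each nondecreasing and preserving the number of particles. An environment is an array $\alpha\in[0,1]^{\mathbb Z^d\times\mathcal T}$. Its law $Q$ is translation invariant and ergodic.

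Given $\alpha$, each pair $(x,T)$ carries an independent Poisson process of *marks*, of rate $\alpha(x,T)$. At a mark, $T$ is applied on $x+\Lambda$. We write $\mathbb E^\alpha$ for expectation given $\alpha$.

Let $T^z$ move one particle from $0$ to $z$ whenever $\eta(0)>0$ and $\eta(z)<K$. We assume throughout:

**(ND)** There is a set $S\subset\Lambda\setminus\{0\}$, generating $\mathbb Z^d$ as a group, such that $T^z\in\mathcal T$ and $\alpha(0,T^z)>0$ a.s. for every $z\in S$.

**Example.** In a misanthrope process, a particle jumps from $x$ to $x+z$ at rate $b_{x,z}(\eta(x),\eta(x+z))\le1$. Here $b_{x,z}(n,m)$ is nondecreasing in $n$, nonincreasing in $m$, and zero if $n=0$ or $m=K$. Each superlevel set $U$ of $b_{x,z}$ defines a monotone map, "jump if the two occupation numbers lie in $U$". So these processes fit the framework, and (ND) holds if $b_{x,z}(1,K-1)>0$ for $z\in S$. This includes $K$-exclusion and exclusion with site or bond disorder. Totally asymmetric jumps are allowed, and the rates need no uniform lower bound.

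Let $\eta^{(k)}(x)$ be the average of $\eta$ over $x+[-k,k]^d$, and let $\bar\eta=\lim_k\eta^{(k)}(0)$ be the density. Let $\mathcal M_n$ be the set of translation invariant laws of $(\alpha,\eta^1,\dots,\eta^n)$, with $\alpha\sim Q$, that are stationary when all $n$ configurations use the same marks. The microscopic current is
$$j(\alpha,\eta)=\sum_{T}\alpha(0,T)\sum_{y\in\Lambda}y\,\big(T\eta(y)-\eta(y)\big).$$
The following is the multidimensional version of the classification in [3].

**Proposition 1.** There is a closed set $\mathcal R\subset[0,K]$, containing $0$ and $K$, with the following properties.

1. For $r\in\mathcal R$ there is a unique $\nu^r\in\mathcal M_1$ with $\bar\eta=r$ a.s. Every element of $\mathcal M_1$ is a mixture of these laws.
2. There is a jointly stationary, translation invariant family $(\alpha,(\zeta^r)_{r\in\mathcal R})$, nondecreasing in $r$, with $(\alpha,\zeta^r)\sim\nu^r$.
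3. The function $G(r)=\int j\,d\nu^r$ is Lipschitz on $\mathcal R$. Moreover,
$$\delta(k):=\sup_{r\in\mathcal R}\int|\eta^{(k)}(0)-r|\,d\nu^r\longrightarrow0.$$

The components of $[0,K]\setminus\mathcal R$ are called *gaps*. Extend $G$ affinely across each gap. For measurable $u_0:\mathbb R^d\to[0,K]$, let $u\in C([0,\infty);L^1_{\rm loc})$ be the Kružkov entropy solution [7] of
$$\partial_tu+\nabla\cdot G(u)=0,\qquad u(\cdot,0)=u_0.$$
(Existence for a Lipschitz flux follows by smooth approximation.)

### 1.3 Results

Let $u^N:\mathbb Z^d\to[0,K]$ satisfy $u^N(\lfloor N\cdot\rfloor)\to u_0$ in $L^1_{\rm loc}$. For processes $\eta^N$, put $\pi^N_t(\phi)=N^{-d}\sum_x\phi(x/N)\eta^N_{Nt}(x)$. The hydrodynamic limit is the statement
$$\sup_{t\le M}\Big|\pi^N_t(\phi)-\int\phi(x)u(x,t)\,dx\Big|\to0\qquad\text{for all }\phi\in C_c(\mathbb R^d),\ M<\infty.\tag{HL}$$

Fix a stochastically increasing family $(\mu_c)_{c\in[0,K]}$ of laws on $\{0,\dots,K\}$, where $\mu_c$ has mean $c$. The binomial laws are one choice. *Product data* means $\eta_0^N\sim\bigotimes_x\mu_{u^N(x)}$, independently of $\alpha$. The laws $\mu_c$ need have no relation to the dynamics.

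**Theorem 1.** Suppose the environment is constant or periodic. For every measurable $u_0:\mathbb R^d\to[0,K]$ and product data, (HL) holds almost surely.

**Theorem 2.** Let $Q$ be ergodic. For almost every $(\alpha,\zeta)$ the following holds. If the $u^N$ take values in $\mathcal R$, the process started from the local equilibrium $\eta^N_0(x)=\zeta^{u^N(x)}(x)$ satisfies (HL) almost surely.

**Theorem 3.** Let $Q$ be ergodic and take product data. Consider the statement that, for every $M$,
$$\lim_{k\to\infty}\limsup_{N\to\infty}\int\!\!\int_0^M\!\!\int_{[-M,M]^d}\big|\mathbb E^\alpha(\eta^N_{Nt})^{(k)}(\lfloor Nx\rfloor)-u(x,t)\big|\,dx\,dt\,Q(d\alpha)=0.\tag{B}$$
If (B) holds for every constant profile $u^N\equiv c$, then it holds for every profile, and (HL) holds in annealed probability.

We do not prove that $\mathcal R=[0,K]$; Theorem 1 holds either way. We verify the hypothesis of Theorem 3 for periodic environments, and leave it open for i.i.d. disorder.

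**Remark 1.** In dimension one it suffices that the initial empirical measure converge [3]. This is false for $d\ge2$. Take simple exclusion on $\mathbb Z^2$ with jumps $e_1,e_2,-e_2$ at rate one, so that $G(u)=(u(1-u),0)$. Start from the profile $\mathbf 1\{x_1<0,\ \lfloor x_2/\varepsilon\rfloor\text{ even}\}$. Each occupied stripe develops its own rarefaction fan. If $\varepsilon=\varepsilon_N\to0$ slowly, the limiting initial density is $\frac12\mathbf 1\{x_1<0\}$. The later density is below $\frac12$ on $-t<x_1<0$, whereas the entropy solution equals $\frac12$ there.

### 1.4 Method

Sections 2–4 adapt established tools: Liggett's coupling [8], the joint environment–particle process of [3], Rezakhanlou's microscopic entropy inequality [10], and DiPerna's measure-valued solutions [6]. They give Theorem 2.

The new argument is in Sections 5–7. As in the kinetic formulation [9], we regard the level $v$ of the local density as travelling at velocity $G'(v)$. We show that this level is insensitive to the noise just downstream of a slower hyperplane. Consequently, it decorrelates from the domains formed at any density that travels at another velocity. This lets us use processes started from homogeneous product measures in place of the missing equilibria.

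## 2. Equilibria

For configurations $A,B$ and $T\in\mathcal T$, monotonicity and conservation give
$$\sum_\Lambda(TA-TB)^+\le\sum_\Lambda\big(T(A\vee B)-TB\big)=\sum_\Lambda(A-B)^+.\tag{2.1}$$
In particular, a common mark never increases the $\ell^1$ distance.

We also use *finite speed of propagation*, which follows by counting chains of overlapping marks. For $L\ge Ct$, outside an event of probability $Ce^{-L/C}$, the value $\eta_t(x)$ is unaffected by marks and initial values at distance more than $L$ from $x$.

**Lemma 2.** Under any law of $(\alpha,\eta,\xi)$ in $\mathcal M_2$, almost surely $\eta\le\xi$ on the event $\{\bar\eta\le\bar\xi\}$.

*Proof.* Apply the generator to $|\eta(0)-\xi(0)|$. Stationarity, translation invariance and (2.1) show that marks which strictly reduce the $\ell^1$ distance occur at rate zero. So a.s. there are none.

Suppose that, with positive probability, $\eta(x)>\xi(x)$ and $\eta(y)<\xi(y)$ for some $x,y$. Put $z^*=\sum_{z\in S}z$. By Poincaré recurrence, $\eta>\xi$ at $x+nz^*$ for infinitely many $n\ge0$. Since $S$ generates $\mathbb Z^d$, for large $n$ the vector $x+nz^*-y$ is a sum of elements of $S$. Hence some self-avoiding path with steps in $S$ contains discrepancies of both signs.

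Apply the maps $T^z$ along the edges of this path, to both configurations, until neither can move. Each then has the form $(0,\dots,0,m,K,\dots,K)$ along the path, so they are ordered there. Their distance has strictly decreased. By (ND), with positive conditional probability the marks touching the path during $[0,1]$ are exactly this finite sequence. This is a contradiction.

Thus $\eta\le\xi$ or $\xi\le\eta$ a.s. By the ergodic theorem, ordered configurations with equal densities are a.s. equal. ∎

*Proof of Proposition 1.* We have $\mathbb E|\eta_t^{(k)}(0)-\eta_0^{(k)}(0)|\le Ct/k$, so densities are conserved. Conditioning on densities therefore preserves $\mathcal M_n$; the environment keeps the law $Q$ by ergodicity.

Let $\mathcal R$ be the set of $r$ for which some law in $\mathcal M_1$ has $\bar\eta=r$ a.s. It contains $0$ and $K$. Disintegration shows that every law in $\mathcal M_1$ is a mixture of such laws.

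Countably many laws in $\mathcal M_1$ have a stationary, translation invariant coupling: start them independently given $\alpha$, use common marks, and take a Cesàro limit. If two of them have densities $r\le r'$, Lemma 2 gives
$$\eta\le\eta',\qquad \mathbb E|\eta(0)-\eta'(0)|=r'-r.$$
This proves uniqueness and the Lipschitz bound on $G$. It also shows that $r\mapsto\int|\eta^{(k)}(0)-r|\,d\nu^r$ is 2-Lipschitz. These functions tend to zero pointwise, hence uniformly, so $\delta(k)\to0$. If $r_n\to r$, any weak limit of $\nu^{r_n}$ then has density $r$. So $\mathcal R$ is closed.

Finally, let $\mathcal R_0$ be a countable dense subset of $\mathcal R$ containing $0$, $K$ and all endpoints of gaps. Couple $(\zeta^r)_{r\in\mathcal R_0}$ as above. For the other $r\in\mathcal R$, set $\zeta^r=\inf\{\zeta^s:s\in\mathcal R_0,\ s\ge r\}$. ∎

## 3. General tools

Call $\alpha$ *generic* if $f(\tau_{\lfloor N\cdot\rfloor}\alpha)\rightharpoonup\int f\,dQ$ weak-$*$ in $L^\infty(\mathbb R^d)$ for every continuous $f$. Almost every $\alpha$ is generic. In this section, $\mathbb E$ is either the annealed expectation or the expectation in a fixed generic environment.

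A *copy* is a realization of the dynamics whose initial configuration may depend on $N$ and is independent of the marks given $\alpha$. We usually suppress $N$. For fields $f=f_N(x,t)$ on $\mathbb Z^d\times[0,\infty)$ we use the following notation.

* $\langle f\rangle=N^{-d-1}\int_0^\infty\sum_xf(x,t)\,dt$. Inside these brackets, a test function $\varphi$ and its derivatives are evaluated at $(x/N,t/N)$.
* $\|f\|_M$ is the average of $\mathbb E|f|$ over $[-MN,MN]^d\times[0,MN]$.
* $f\approx g$ means $\|f-g\|_M\to0$ for every $M$.
* For fields indexed by $v\in[0,K]$, "$f_v\approx g_v$ on $A$" means $\int_A|f_v-g_v|\,dv\approx0$.

### 3.1 An entropy for four copies

For four configurations put
$$W=\big((\eta^1\vee\eta^2)-(\eta^3\wedge\eta^4)\big)^+.$$
Let $W^{x,T}$ be its value after $T$ is applied to all four on $x+\Lambda$, and define
$$J(x)=\sum_T\alpha(x,T)\sum_{y\in\Lambda}y\,(W^{x,T}-W)(x+y).$$
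We have $T\eta^1\vee T\eta^2\le T(\eta^1\vee\eta^2)$ and $T\eta^3\wedge T\eta^4\ge T(\eta^3\wedge\eta^4)$. With (2.1), this gives $\sum_{x+\Lambda}W^{x,T}\le\sum_{x+\Lambda}W$.

Let $R=\operatorname{diam}\Lambda$ and $0\le\psi\in C_c^\infty(\mathbb R^{d+1})$. Suppose four copies share their marks within distance $R$ of the support of $\psi$. Dynkin's formula and Taylor expansion give
$$0\le\sum_x\psi(x,0)\,\mathbb EW_0(x)+\int_0^\infty\!\sum_x\Big(\mathbb E[W\partial_t\psi+J\cdot\nabla\psi]+C\sup_{|x'-x|\le R}|\nabla^2\psi(x',t)|\Big)dt.\tag{3.1}$$
If $\eta^1=\eta^2$ and $\eta^3=\eta^4=0$, then $W$ is conserved and (3.1) holds for $\psi$ of either sign.

### 3.2 Local equilibrium

Fix $e\in\{\pm e_1,\dots,\pm e_d\}$ and $\lambda\in\mathbb R$, and put
$$X(x,t)=e\cdot x-\lambda t.$$
Suppose that for each $N$ and $y\in\mathbb R$ we have four copies that share their marks in $\{X\le y\}$. Suppose the law of each pair $(\alpha,\eta^i)$ does not depend on $y$. Let $0\le\omega_N\in C_c^\infty(\mathbb R)$ satisfy
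$$\sup_N\int\omega_N<\infty,\qquad\int|\omega_N'|\to0,\qquad\min\operatorname{supp}\omega_N\to\infty.\tag{3.2}$$
If all marks are shared, $y$ and $\omega_N$ can be omitted from what follows.

**Lemma 3.** Let $\varphi\ge0$ be a test function or the indicator of a box. Give $(x,t,y)$ the weight $N^{-d-1}\varphi(x/N,t/N)\,\omega_N(y-X(x,t))$. Every limit point of the weighted law of $\tau_x(\alpha,\eta^1_t,\dots,\eta^4_t)$ is a multiple of an element of $\mathcal M_4$.

*Proof.* A unit shift in $x$ changes the weight by $o(1)$ in total variation, so limits are translation invariant. The environment marginal is proportional to $Q$, by genericity in the quenched case.

Let $f$ be a continuous local function and $L$ the generator with common marks. For large $N$, on the support of the weight, the marks that affect $f\circ\tau_x$ are shared. Hence $\frac{d}{dt}\mathbb E[f\circ\tau_x]=\mathbb E[Lf\circ\tau_x]$ there. Integrate by parts in $t$. The boundary terms and the time derivative of the weight have total mass $o(1)$. So $Lf$ has integral zero under any limit, which gives stationarity. ∎

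Let $[s]$ be the point of $\mathcal R$ nearest to $s$, the smaller one in case of a tie. Apply Lemma 3 to nearly maximizing initial laws and use Proposition 1. For fixed $k,m,M$ and $x_0\in\mathbb Z^d$, we get
$$\limsup_N\ \sup_{\text{initial laws}}\big\|\eta^{(k)}(\cdot+x_0)-[\eta^{(m)}]\big\|_M\le\delta(k)+2\delta(m).$$
Choose integers $\ell=\ell_N\to\infty$, with $\ell=o(N)$, so slowly that for $m=\ell$ the supremum is at most $\delta(k)+2\delta(\ell)+1/\ell$, for all integers $k,M\le\ell$ and all $|x_0|\le5\ell$. Define the *local density* of a copy by
$$\rho(x,t)=[\eta_t^{(\ell)}(x)]\in\mathcal R.$$
It is a nondecreasing function of the configuration. For every copy,
$$\limsup_N\|\eta^{(k)}-\rho\|_M\le\delta(k),\qquad\rho(\cdot+x_N,\cdot)\approx\rho\quad\text{if }|x_N|\le5\ell.\tag{3.3}$$

**Lemma 4.** Let $\rho_1,\dots,\rho_4$ be the local densities of the four copies, and put
$$\Psi(\rho_1,\dots,\rho_4)=\int_0^K\big(1,G'(v)\big)\,\mathbf 1\{\rho_3\wedge\rho_4\le v<\rho_1\vee\rho_2\}\,dv.$$
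For every test function $\varphi$, with the copies taken at $y=X(x,t)+z$,
$$\Big\langle\varphi\int\omega_N(z)\,\mathbb E\big[(W,J)-\Psi(\rho_1,\dots,\rho_4)\big]\,dz\Big\rangle\to0.$$

*Proof.* Consider a law in $\mathcal M_4$ and condition on the order of the four densities. By Lemma 2, the configurations are ordered in the same way. So $(W,J)(0)$ is either zero or a difference $(\eta^i(0),j(\alpha,\eta^i))-(\eta^{i'}(0),j(\alpha,\eta^{i'}))$. The conditioned marginals lie in $\mathcal M_1$. Proposition 1 therefore gives
$$\mathbb E(W,J)(0)=\mathbb E\Psi(\bar\eta^1,\dots,\bar\eta^4).$$

By linearity we may take $\varphi\ge0$. The function $\Psi$ is Lipschitz. By (3.3), replacing each $\rho_i$ with its $k$-block average costs $C\delta(k)$ in the limit. By Lemma 3 and the identity above, the resulting expression is asymptotically at most $C\delta(k)$ in absolute value. Let $k\to\infty$. ∎

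In particular, take two copies $\eta,\xi$ with common marks and local densities $\rho,\rho'$. Apply (3.1) and Lemma 4 to $(\eta,\eta,\xi,\xi)$. For $0\le\varphi\in C_c^\infty(\mathbb R^{d+1})$,
$$N^{-d}\sum_x\varphi(\tfrac xN,0)\,\mathbb E(\eta_0-\xi_0)^+(x)+\Big\langle\int_0^K\big(\partial_t\varphi+G'(v)\cdot\nabla\varphi\big)\,\mathbb P(\rho'\le v<\rho)\,dv\Big\rangle\ge-o(1).\tag{3.4}$$
If $\xi\equiv0$, the left side tends to zero.

### 3.3 Uniqueness and concentration

The next lemma is a form of DiPerna's theorem [6]. We include the proof because $G$ is only Lipschitz.

**Lemma 5.** Let $\sigma_{x,t}$ be a measurable family of probability measures on $[0,K]$. Put
$$F(c)=\int_c^K\sigma((v,K])\,dv,\qquad H(c)=\int_c^KG'(v)\,\sigma((v,K])\,dv.$$
Suppose that for all $c\in[0,K]$ and $0\le\varphi\in C_c^\infty(\mathbb R^{d+1})$,
$$\iint_{t>0}\big(F(c)\partial_t\varphi+H(c)\cdot\nabla\varphi\big)+\int(u_0-c)^+\varphi(\cdot,0)\ge0,\tag{3.5}$$
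with equality for $c=0$. Then $\sigma_{x,t}=\delta_{u(x,t)}$ a.e.

*Proof.* Since $|s-c|=2(s-c)^+-(s-c)$, the corresponding inequality holds for the entropy $|s-c|$, with flux $q(s,c)=\operatorname{sgn}(s-c)(G(s)-G(c))$.

Use it with $c=u(x',t')$ and the test function $\varphi(x,t)\kappa(x-x',t-t')$, where $\kappa$ is a mollifier supported in $t<t'$. Add the entropy inequality for $u$ in the variables $(x',t')$, with its constant sampled from $\sigma_{x,t}$. After integration in all variables, the derivatives of $\kappa$ cancel. As $\kappa$ concentrates, the initial term vanishes because $u(\cdot,t')\to u_0$ in $L^1_{\rm loc}$. Thus
$$\iint_{t>0}\int\big(|s-u|\,\partial_t\varphi+q(s,u)\cdot\nabla\varphi\big)\,\sigma_{x,t}(ds)\ge0.$$
By truncation we may take $\varphi=\exp\big(-\sqrt{1+|x|^2}-(1+\operatorname{Lip}G)t\big)$. This gives $\iint\varphi\int|s-u|\,d\sigma\le0$. ∎

**Lemma 6.** Fix $\alpha$, let $\eta_0^N$ have independent coordinates, and let $\phi\in C_c^1$. The functions $t\mapsto\mathbb E^\alpha\pi^N_t(\phi)$ are Lipschitz, uniformly in $N$. Almost surely,
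$$\sup_{t\le M}|\pi^N_t(\phi)-\mathbb E^\alpha\pi^N_t(\phi)|\to0.$$

*Proof.* By conservation, a mark makes $\pi^N(\phi)$ jump by $O(N^{-d-1})$, and only marks at $O(N^d)$ sites do so. This gives the Lipschitz bound. By Poisson tail bounds, a.s. the oscillation of $\pi^N_\cdot(\phi)$ on each rational interval is eventually at most $C$ times its length. So it suffices to treat a fixed $t$.

Delete all marks and particles outside a box of side $CN$. By finite speed, this changes $Z=N^d\pi^N_t(\phi)$ only with exponentially small probability. The number $n$ of remaining marks is Poisson with mean $O(N^{d+1})$, and given $n$ they are i.i.d. By (2.1), changing one initial value, or inserting or deleting one mark, changes $Z$ by $O(1)$.

The bounded differences inequality gives
$$\mathbb P\big(|Z-\mathbb E[Z\mid n]|>\varepsilon N^d\,\big|\,n\big)\le2\exp\Big(-\frac{\varepsilon^2N^{2d}}{C(n+N^d)}\Big).$$
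Also, $\mathbb E[Z\mid n]$ is Lipschitz in $n$. Poisson tail bounds then yield $\mathbb P(|Z-\mathbb EZ|>\varepsilon N^d)\le C_\varepsilon\exp(-N^{d-1}/C_\varepsilon)$. This is summable because $d\ge2$. ∎

## 4. Proof of Theorem 2

For almost every $(\alpha,\zeta)$, the environment is generic and $\zeta^r(\lfloor N\cdot\rfloor)\rightharpoonup r$ for all $r\in\mathcal R_0$.

We also need the local density of $\zeta^r_t$ to be $\approx r$ under the conditional law given $(\alpha,\zeta)$. The annealed process $\zeta^r_t$ is stationary in space and time. By the ergodic theorem and conditional bounded convergence, the conditional quantity $\|(\zeta^r)^{(k)}-r\|_M$ converges a.s. as $N\to\infty$ to a variable $A_k$ of mean at most $\delta(k)$. Fatou's lemma gives $\liminf_kA_k=0$ a.s., and (3.3) gives the claim. Fix $(\alpha,\zeta)$ with all these properties for every $r\in\mathcal R_0$.

Next we check that $\eta^N_0(\lfloor N\cdot\rfloor)\rightharpoonup u_0$. Cover $\mathcal R$ by finitely many relatively open sets $O_i\subset[r_i,r_i']$, with $r_i,r_i'\in\mathcal R_0$ and $r_i'-r_i\le\varepsilon$. On $\{u_0\in O_i\}$ we have $\zeta^{r_i}\le\eta_0^N\le\zeta^{r_i'}$, outside a set of locally vanishing measure. So every weak limit is within $\varepsilon$ of $u_0$.

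The same argument applies to $u^N\vee c$ for $c\in\mathcal R_0$. Since $(\eta_0^N-\zeta^c)^+(x)=\zeta^{u^N(x)\vee c}(x)-\zeta^c(x)$, this field converges weakly to $(u_0-c)^+$.

Along a subsequence, the laws of $\rho(\lfloor Nx\rfloor,Nt)$ converge to a Young measure $\sigma_{x,t}$ supported on $\mathcal R$. Taking $\xi=\zeta^c$ in (3.4) gives (3.5) for $c\in\mathcal R_0$, with equality for $c=0$. Continuity extends it to $c\in\mathcal R$. Since $\sigma$ and $u_0$ are carried by $\mathcal R$, the left side of (3.5) is affine in $c$ on each gap. So (3.5) holds for all $c$.

Lemma 5 gives $\sigma=\delta_u$. By (3.3), the mean of $\eta^N_{Nt}(\lfloor Nx\rfloor)$ converges weakly to $u$ in space-time. Lemma 6, applied to a countable dense set of functions $\phi$, gives (HL). ∎

## 5. Resampling a half-space

From now on $\mathbb E$ is annealed and $\eta$ starts from product data. Let $(U_x)$ be i.i.d. uniform variables, and let $\xi_0^c(x)$ be the $U_x$-quantile of $\mu_c$. Set $\eta_0(x)=\xi_0^{u^N(x)}(x)$. Run $\eta$, all the $\xi^c$ and all the $\zeta^r$ with the same marks, taking $\zeta_0$ independent of $(U_x)$ given $\alpha$.

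Write $\rho$ and $\rho^c$ for the local densities of $\eta$ and $\xi^c$, and put
$$\chi_v=\mathbf 1\{\rho>v\},\qquad\chi^c_v=\mathbf 1\{\rho^c>v\}.$$
The local density of $\zeta^r$ is $\approx r$.

The *noise* consists of the marks and the variables $U_x$, the latter placed at $(x,0)$. Given $\alpha$, the noise in disjoint regions is independent. At a point $(x,t)$, let $\mathcal F(z)$ be generated by $\alpha$ and the noise in $\{X\le X(x,t)+z\}$. Put
$$D(v,z)=\mathbb E\operatorname{Var}\big(\chi_v\mid\mathcal F(z)\big).$$
This deterministic field is nonincreasing in $z$. It is constant in $v$ on each gap, because $\rho\in\mathcal R$.

Let $\beta$ be smooth and nondecreasing, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. For $h>0$ and large $N$, set
$$\theta(z)=\beta(z/\ell)-\beta\big(z/(hN)\big)\ge0,\qquad\Delta(v)=\int\theta'(z)D(v,z)\,dz.$$
Monotonicity of $D$ gives
$$\Delta(v)\ge D(v,2\ell)-D(v,hN)\ge0.\tag{5.1}$$
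So $\Delta(v)$ controls the sensitivity of $\chi_v$ to the noise in a slab adjacent to $(x,t)$.

**Proposition 7 (half-space inequality).** Let $r<r'$ lie in $\mathcal R$, and define
$$p(v,z)=\begin{cases}\mathbb P(\rho\le v),&v<r,\\ D(v,z),&r\le v<r',\\ \mathbb P(\rho>v),&v\ge r'.\end{cases}$$
For $0\le\varphi\in C_c^\infty(\mathbb R^d\times(0,\infty))$,
$$\int_r^{r'}(e\cdot G'(v)-\lambda)\,\langle\varphi\Delta(v)\rangle\,dv\le\Big\langle\int\frac{\theta(z)}N\int_0^K\big(\partial_t\varphi+G'(v)\cdot\nabla\varphi\big)\,p(v,z)\,dv\,dz\Big\rangle+o(1).\tag{5.2}$$
In particular, the left side is at most $C_\varphi h+o(1)$, where $C_\varphi$ does not depend on $\lambda,h,r,r'$.

*Proof.* For $y\in\mathbb R$, construct $\tilde\eta$ like $\eta$, after resampling the noise in $\{X>y\}$ independently given $\alpha$. The four copies $(\eta,\zeta^r,\tilde\eta,\zeta^{r'})$ share their marks in $\{X\le y\}$.

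At $y=X(x,t)+z$, the local densities $\rho$ and $\tilde\rho$ are conditionally i.i.d. given $\mathcal F(z)$. Hence $\mathbb P(\tilde\rho\le v<\rho)=D(v,z)$. Checking the three ranges of $v$ gives
$$\mathbb P(\tilde\rho\wedge r'\le v<\rho\vee r)=p(v,z).$$

Apply (3.1) with $\psi(x,t)=\varphi(x/N,t/N)\,\theta(y-X(x,t))$. This is allowed because $\theta$ vanishes below $\ell$. Integrate over $y$ and divide by $N^{d+1}$. The second-derivative term contributes $O(1/\ell)$, and we obtain
$$\Big\langle\varphi\int\theta'(z)\,\mathbb E[e\cdot J-\lambda W]\,dz\Big\rangle\le\Big\langle\int\frac{\theta(z)}N\,\mathbb E[W\partial_t\varphi+J\cdot\nabla\varphi]\,dz\Big\rangle+o(1).$$

The weights $\theta/N$, $\beta'(z/\ell)/\ell$ and $\beta'(z/(hN))/(hN)$ satisfy (3.2). By Lemma 4, we may replace $\mathbb E(W,J)$ with $\int_0^K(1,G'(v))\,p(v,z)\,dv$ on both sides. For $v\notin[r,r')$, $p$ does not depend on $z$. These $v$ contribute nothing on the left, because $\int\theta'=0$. This proves (5.2). The last assertion follows from $\int\theta\le2hN$. ∎

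We will use (5.2) through the following observation.

**(★)** Suppose $g\in L^\infty[0,K]$ is constant on each gap and $\int_r^{r'}g\le0$ for all $r<r'$ in $\mathcal R$. Then $g\le0$ a.e.

Indeed, a primitive of $g$ is nonincreasing on $\mathcal R$ and affine on each gap.

## 6. Levels with different velocities decorrelate

Say that a bounded field is *determined by* regions $A_{x,t}$ if it is $\approx$ a bounded field measurable with respect to $\alpha$ and the noise in $A_{x,t}$. Equivalently, it is $\approx$ its own conditional expectation given these variables.

**Lemma 8.** Let $c\in[0,K]$.

* On $\{v:e\cdot G'(v)>\lambda\}$, the field $\chi^c_v$ is determined by $\{X\le X(x,t)-3\ell\}$.
* On $\{v:e\cdot G'(v)<\lambda\}$, it is determined by $\{X\ge X(x,t)+3\ell\}$.

*Proof.* The second statement is the first with $(-e,-\lambda)$ in place of $(e,\lambda)$.

Apply Proposition 7 to $\eta=\xi^c$. By translation invariance, $p$ and $D$ do not depend on $x$. By finite speed, there is $V=V(\lambda)$ such that, for every $\varepsilon'>0$,
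$$D(v,z)\to0\quad\text{uniformly on }z\ge Vt+\varepsilon'N.\tag{6.1}$$

Fix $M\ge2$, $h>V(M+1)$ and $\varepsilon\in(0,1)$. Take $\varphi(x,t)=\varphi_0(x)\gamma(t)$, with $\varphi_0\ge0$ and $\int\varphi_0=1$. Let $\gamma$ rise from $0$ to $1$ on $[\varepsilon,2\varepsilon]$, fall back to $0$ on $[M,M+\varepsilon]$, and be constant elsewhere. The right side of (5.2) has three parts.

*The term containing $\nabla\varphi$* tends to zero, since $\int\nabla\varphi_0=0$.

*The term containing $\partial_t\varphi$, for $v\notin[r,r')$,* is a bounded multiple of
$$\big\langle\partial_t\varphi\;\mathbb E[(r-\rho^c)^++(\rho^c-r')^+]\big\rangle.$$
By Lemma 4, the expectation can be replaced with
$$\mathbb E\big[(\zeta^r_t-\xi^c_t)^+(0)+(\xi^c_t-\zeta^{r'}_t)^+(0)\big].$$
This quantity does not depend on $N$. By (2.1) and translation invariance it is nonincreasing in $t$, so it converges as $t\to\infty$. Since $\int\gamma'=0$, this part also tends to zero.

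*The term containing $\partial_t\varphi$, for $v\in[r,r')$,* has a positive integrand only when $t\le2\varepsilon N$. By (6.1), it is at most $2KV\varepsilon+o(1)$.

On the left side of (5.2), replacing $\gamma$ with $\mathbf 1_{[0,M]}$ costs $O(\varepsilon)$. Let $\Delta_*$ be a weak-$*$ limit point, in $L^\infty[0,K]$, of $N^{-1}\int_0^{MN}\Delta(\cdot)\,dt$. Letting $\varepsilon\to0$ gives
$$\int_r^{r'}(e\cdot G'-\lambda)\,\Delta_*\le0\qquad\text{for all }r<r'\text{ in }\mathcal R.$$
Since $\Delta_*\ge0$, (★) shows that $\Delta_*=0$ a.e. on $\{e\cdot G'>\lambda\}$. By (5.1) and (6.1), $D(v,2\ell)\approx0$ on this set. So there $\chi^c_v$ is determined by $\{X\le X(x,t)+2\ell\}$. Finally, $\chi_v^c(x,t)\approx\chi^c_v(x-5\ell e,t)$ by (3.3), which moves the boundary to $X(x,t)-3\ell$. ∎

From here on, assume the hypothesis of Theorem 3. By (3.3), it says that
$$\mathbb E^\alpha\rho^c\approx c\qquad\text{for every }c\in[0,K].\tag{6.2}$$

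A *flat* is a maximal nondegenerate interval on which $G$ is affine. Distinct flats have disjoint interiors, and adjacent flats have different slopes. Every gap lies in a flat. Let $\mathcal E$ be the closed set obtained from $[0,K]$ by removing $(a,b)$ for each flat $[a,b]$.

**Lemma 9.** If $c\in\mathcal E$, then $\rho^c\approx c$. If $c$ lies in a flat $I$, then $\operatorname{dist}(\rho^c,I)\approx0$.

*Proof.* The argument resembles Tartar's reduction of Young measures [13], with independence in place of compensated compactness. Define the continuous nondecreasing functions
$$g_\pm(s)=\int_0^s\mathbf 1\{\pm(e\cdot G'(v)-\lambda)>0\}\,dv.$$
By Lemma 8, $g_+(\rho^c)$ and $g_-(\rho^c)$ are determined by disjoint regions. Their covariance given $\alpha$ is therefore $\approx0$.

Sample $\alpha$ from $Q$ and $t$ uniformly from $[0,MN]$. The conditional law of $\rho^c(0,t)$ is then a random element of a compact space of probability measures. Any limit in distribution is supported on laws $\sigma$ with two properties: $\sigma$ has mean $c$, by (6.2), and $\operatorname{Cov}_\sigma(g_+,g_-)=0$ for every $e$ and every rational $\lambda$.

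Let $[s_0,s_1]$ be the convex hull of the support of such a $\sigma$. We have
$$0=\iint\big(g_+(s)-g_+(s')\big)\big(g_-(s)-g_-(s')\big)\,\sigma(ds)\,\sigma(ds').$$
The integrand is continuous and nonnegative, so it vanishes at $(s_0,s_1)$. Thus one of the sets $\{e\cdot G'>\lambda\}$ and $\{e\cdot G'<\lambda\}$ is null in $[s_0,s_1]$. This holds for all $e$ and all rational $\lambda$, so $G'$ is a.e. constant on $[s_0,s_1]$.

Hence either $\sigma=\delta_c$, or $c$ is interior to a flat that contains the support of $\sigma$. ∎

**Proposition 10.** Let $I=[a,b]$ be a flat of slope $w$, let $c\in I$, and let $s\in[0,K]$. Then
$$\Gamma(v):=\mathbb E\big[\chi_v\,\chi^s_v\,(\rho^c-c)\big]\approx0\qquad\text{on }\{v:G'(v)\ne w\}.$$

*Proof.* It suffices to work on $\{e\cdot(G'-w)>0\}$ for each $e$. Fix a test function $\varphi\ge0$ supported in $\mathbb R^d\times(0,M)$. For $\varepsilon>0$, choose
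$$\lambda=e\cdot w+\varepsilon,\qquad h=2\varepsilon M.$$
We only consider times $t\le MN$.

By Lemma 9, $\rho^c\approx a+\int_a^b\chi^c_v\,dv$. We apply Lemma 8 to this integral in two ways.

* With speed $\lambda$, it shows that $\rho^c$ is determined by $\{X\ge X(x,t)+3\ell\}$. Hence $\mathbb E[\rho^c\mid\mathcal F(2\ell)]\approx\mathbb E^\alpha\rho^c\approx c$.
* With speed $\lambda'=e\cdot w-\varepsilon$, it shows that $\rho^c$ is determined by the set of $(x',t')$ with $t'\ge0$ and $e\cdot x'-\lambda't'\le e\cdot x-\lambda't$. On that set, $X(x',t')\le X(x,t)+2\varepsilon t$. Hence $\mathbb E[\rho^c\mid\mathcal F(hN)]\approx\rho^c$.

Therefore $\rho^c-c\approx\Pi\rho^c$, where $\Pi$ is the orthogonal projection
$$\Pi=\mathbb E[\,\cdot\mid\mathcal F(hN)]-\mathbb E[\,\cdot\mid\mathcal F(2\ell)].$$

On $\{e\cdot G'>\lambda\}$, Lemma 8 also gives $\chi^s_v\approx\kappa_v:=\mathbb E[\chi^s_v\mid\mathcal F(2\ell)]$. Multiplication by $\kappa_v$ commutes with $\Pi$. So on this set,
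$$\Gamma(v)\approx\mathbb E[\chi_v\kappa_v\,\Pi\rho^c]=\mathbb E[\kappa_v\rho^c\,\Pi\chi_v].$$
By Cauchy–Schwarz and (5.1), the square of the last expression is at most
$$K^2\,\mathbb E(\Pi\chi_v)^2=K^2\big(D(v,2\ell)-D(v,hN)\big)\le K^2\Delta(v).$$

Let $\Gamma_*$ be a weak-$*$ limit point of $\langle\varphi\Gamma(\cdot)^2\rangle$; it does not involve $\varepsilon$. Along a further subsequence, let $\Delta_\varepsilon\ge0$ be a weak-$*$ limit of $\langle\varphi\Delta(\cdot)\rangle$. The bound above and Proposition 7 give
$$\Gamma_*\le K^2\Delta_\varepsilon\ \text{ on }\{e\cdot(G'-w)>\varepsilon\},\qquad\int_r^{r'}\big(e\cdot(G'-w)-\varepsilon\big)\Delta_\varepsilon\le2C_\varphi M\varepsilon.$$
The functions $\Delta_\varepsilon$ are uniformly bounded and constant on gaps. Let $\Delta_0$ be a weak-$*$ limit point as $\varepsilon\to0$. By (★), $\Delta_0=0$ a.e. on $\{e\cdot(G'-w)>0\}$. On the same set $\Gamma_*\le K^2\Delta_0$, so $\Gamma_*=0$ there. ∎

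## 7. Proofs of Theorems 3 and 1

### Step 1. Entropy inequalities with random reference densities

Let $\mathcal C$ be a countable dense subset of $[0,K]$ that contains $0$, $K$, all endpoints of flats, and a dense subset of $\mathcal E$. Along a subsequence, the laws of $(\rho,(\rho^c)_{c\in\mathcal C})$ at $(\lfloor Nx\rfloor,Nt)$ converge to a Young measure $P=P_{x,t}$. Denote its expectation by $E$, and keep the names of the coordinates.

For a.e. $(x,t)$, the following hold for all $c,s\in\mathcal C$.

1. $\rho^c$ is nondecreasing in $c$, and $E\rho^c=c$.
2. $\rho^c=c$ if $c\in\mathcal E$, and $\rho^c\in I$ if $c$ lies in a flat $I$.
3. If $c$ lies in a flat of slope $w$, then for a.e. $v$ with $G'(v)\ne w$,
$$E\big[\mathbf 1\{\rho\wedge\rho^s>v\}\,(\rho^c-c)\big]=0.\tag{7.1}$$

The first two follow from monotonicity, (6.2) and Lemma 9. For the third, integrate in $v$ over $\{G'\ne w\}$ intersected with a rational interval. This gives a continuous function of the coordinates, so Proposition 10 passes to the limit.

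For $c\in\mathcal C$, define
$$F(c)=E(\rho-\rho^c)^+,\qquad H(c)=\int_0^KG'(v)\,P(\rho^c\le v<\rho)\,dv.$$
By property 1, both are Lipschitz in $c$. Extend them to $[0,K]$, and put $f=-\partial_cF\in[0,1]$.

At time zero, $\mathbb E(\eta_0-\xi_0^c)^+(x)=(u^N(x)-c)^+$. So (3.4) shows that this pair $F,H$ satisfies (3.5) for every $c$, with equality for $c=0$. Lemma 5 does not yet apply, because $F$ is not known to be convex in $c$.

By property 2,
$$F(c)=\int_c^KP(\rho>v)\,dv,\qquad H(c)=\int_c^KG'(v)P(\rho>v)\,dv\qquad(c\in\mathcal E).\tag{7.2}$$
In particular, $f(v)=P(\rho>v)$ for a.e. $v\in\mathcal E$. On a flat $[a,b]$ of slope $w$, property 2 gives
$$H(c)-H(b)=w\,\big(F(c)-F(b)\big).\tag{7.3}$$

### Step 2. Convexity can fail only within a flat

We claim that $f(v)\ge f(v')$ for a.e. $v<v'$ that do not lie in the same flat.

For $c<c'$ in $\mathcal C$, put
$$Y_{c,c'}=\rho^{c'}-\rho^c,\qquad Z_{c,c'}=\rho\wedge\rho^{c'}-\rho\wedge\rho^c.$$
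Then $0\le Z_{c,c'}\le Y_{c,c'}$ and $EZ_{c,c'}=\int_c^{c'}f$.

Suppose $c,c'$ lie in a flat $I=[a,b]$ of slope $w$. If $b<K$, maximality of $I$ implies that $\{G'\ne w\}$ has positive measure in every interval $(b,b+\varepsilon)$. The same holds to the left of $a$ if $a>0$. Take $s=K$ in (7.1), and let $v\downarrow b$ or $v\uparrow a$. This shows that $Y_{c,c'}$ is uncorrelated with $\mathbf 1\{\rho>b\}$ and with $\mathbf 1\{\rho\ge a\}$. When $b=K$ or $a=0$, the corresponding statement is trivial. Since
$$\mathbf 1\{\rho>b\}\,Y_{c,c'}\le Z_{c,c'}\le\mathbf 1\{\rho\ge a\}\,Y_{c,c'},$$
we obtain
$$P(\rho>b)\le f\le P(\rho\ge a)\qquad\text{a.e. on }I.$$
Together with (7.2), this proves the claim except when $v,v'$ lie in adjacent flats.

Now let $I=[a,b]$ and $I'=[b,b']$ be adjacent flats. Take $c<c'$ in $I\cap\mathcal C$ and $s<s'$ in $I'\cap\mathcal C$. We have
$$Z_{s,s'}=\int_{I'}\big(\mathbf 1\{\rho\wedge\rho^{s'}>v\}-\mathbf 1\{\rho\wedge\rho^{s}>v\}\big)\,dv.$$
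The two flats have different slopes, so (7.1) gives $E[Z_{s,s'}Y_{c,c'}]=(c'-c)EZ_{s,s'}$. Exchanging their roles gives $E[Z_{c,c'}Y_{s,s'}]=(s'-s)EZ_{c,c'}$.

If $Z_{s,s'}>0$, then $\rho>b$, and so $Z_{c,c'}=Y_{c,c'}$. Hence $Z_{s,s'}Y_{c,c'}\le Z_{c,c'}Y_{s,s'}$ pointwise. Taking expectations,
$$\frac1{s'-s}\int_s^{s'}f\le\frac1{c'-c}\int_c^{c'}f.$$
This completes the proof of the claim.

### Step 3. Convexification preserves the entropy inequalities

Define $\hat F=F$ on $\mathcal E$. On each flat $I$, let $\hat F$ be the largest convex minorant of $F|_I$. It agrees with $F$ at the endpoints of $I$.

The function $\hat F$ is Lipschitz; put $\hat f=-\partial_c\hat F$. Then $\hat f=f$ a.e. on $\mathcal E$. On a flat, $\hat f$ is nonincreasing and lies between the essential bounds of $f$ on that flat. By Step 2, $\hat f$ is nonincreasing on $[0,K]$, with values in $[0,1]$. So $\hat f(v)=\sigma((v,K])$ a.e., for a probability measure $\sigma=\sigma_{x,t}$ on $[0,K]$.

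Put $\hat H(c)=\int_c^KG'\hat f$. We show that $(\hat F,\hat H)$ satisfies (3.5).

The function $\hat f-P(\rho>\cdot)$ vanishes a.e. on $\mathcal E$. It has integral zero on each flat, where $G'$ is constant. By (7.2), $\hat H=H$ on $\mathcal E$. So (3.5) holds for $c\in\mathcal E$, with equality at $c=0$.

Fix a flat $I=[a,b]$ of slope $w$, and write $\mathcal D=\partial_t+w\cdot\nabla$. The left side of (3.5) for $(F(c),H(c))$ is a nonnegative distribution, hence a Radon measure $m_c$ on $\mathbb R^{d+1}$. For $c\in I$, define
$$\Theta_c(x,t)=\begin{cases}F(c)-F(b),&t>0,\\ \big((u_0-c)^+-(u_0-b)^+\big)(x-wt),&t<0.\end{cases}$$
By (7.3),
$$\mathcal D\Theta_c=m_b-m_c\le m_b\qquad\text{on }\mathbb R^{d+1}.$$

The inequality $\mathcal D\Theta\le m_b$ is preserved by convex combinations. It is also preserved by the minimum of two functions: mollify both, note that the gradient of their minimum equals one of the two gradients a.e., and remove the mollification. By bounded convergence, it is preserved by countable infima of uniformly bounded functions.

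For $c\in I$, let $\hat\Theta_c$ be the infimum of $\vartheta\Theta_{c_1}+(1-\vartheta)\Theta_{c_2}$ over all representations $c=\vartheta c_1+(1-\vartheta)c_2$ with $c_1,c_2\in I\cap\mathcal C$ and $\vartheta\in[0,1]$. Then $\mathcal D\hat\Theta_c\le m_b$.

For $t>0$ we have $\hat\Theta_c=\hat F(c)-F(b)$. For $t<0$ we have $\hat\Theta_c=\Theta_c$, because $(u_0-c)^+$ is convex in $c$. Moreover, $\hat H(c)=H(b)+w(\hat F(c)-F(b))$. So the left side of (3.5) for $(\hat F(c),\hat H(c))$ is the distribution $m_b-\mathcal D\hat\Theta_c$, which is nonnegative.

Lemma 5 now applies and gives
$$\hat F(c)=(u-c)^+\qquad\text{for all }c,\text{ for a.e. }(x,t).$$

### Step 4. Conclusion

Taking $c=0$ gives $E\rho=u$.

We also have $F(u)=0$. This is immediate if $u\in\mathcal E$. Otherwise, $0=\hat F(u)$ is a convex combination of values $F(c_1),F(c_2)$ with $c_1\le u\le c_2$ and positive weight on $c_1$. Since $F$ is nonnegative and nonincreasing, $F(u)\le F(c_1)=0$.

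Consequently, for $c\in\mathcal C$, the rescaled field $\mathbb E(\rho-\rho^c)^+$ tends to zero in $L^1_{\rm loc}$ on $\{u\le c\}$. By Jensen's inequality and (6.2), so does $\mathbb E(\mathbb E^\alpha\rho-c)^+$. Using finer and finer finite subsets of $\mathcal C$, we get $\mathbb E(\mathbb E^\alpha\rho-u)^+\to0$ in $L^1_{\rm loc}$. Since $\mathbb E\rho\rightharpoonup u$, it follows that
$$\mathbb E\,|\mathbb E^\alpha\rho-u|\to0\qquad\text{in }L^1_{\rm loc}(\mathbb R^d\times[0,\infty)).$$
The limit does not depend on the subsequence. With (3.3), this proves (B).

For $\phi\in C_c^1$, (B) implies that $\mathbb E^\alpha\pi^N_t(\phi)\to\int\phi\,u(\cdot,t)$ in $L^1(dt\otimes Q)$ on bounded time intervals. These functions are uniformly Lipschitz in $t$, so
$$\sup_{t\le M}\Big|\mathbb E^\alpha\pi^N_t(\phi)-\int\phi\,u(\cdot,t)\Big|\to0\qquad\text{in }L^1(Q).\tag{7.4}$$
Lemma 6 then gives (HL) in annealed probability. This proves Theorem 3. ∎

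*Proof of Theorem 1.* Take $Q$ uniform on the finitely many translates of the environment. The function $x\mapsto\mathbb E^\alpha\xi^c_t(x)$ has the periods of the environment. By conservation, its average over a period is $c$. Its $k$-block averages are therefore $c+O(1/k)$, uniformly in $t$. So (B) holds for constant profiles, and Theorem 3 applies.

Since $Q$ has finite support, (7.4) holds for each environment separately. Lemma 6, applied to a countable dense set of functions $\phi$, gives (HL) almost surely. ∎
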